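\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cE}{{\mathcal E}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{question}{Question}
\newtheorem{remark}[theorem]{Remark}

\allowdisplaybreaks \numberwithin{equation}{section}

\begin{document}

\title[Mobility Edges with Smooth Density of States]{Mobility Edges with Smooth Density of States for a Dense Set of Ergodic Schr\"odinger Operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

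\begin{abstract}
We study Schr\"odinger operators in $L^2(\R)$ generated by an arbitrary aperiodic ergodic flow on a compact metric space. For a dense set of continuous sampling functions, we prove that there is exactly one mobility edge and that it lies in the interior of the spectrum. Below it the Lyapunov exponent is positive and Anderson localization holds. Above it the spectrum is purely absolutely continuous. The integrated density of states and the Lyapunov exponent are $C^\infty$ through the transition. In particular, all of this occurs for arbitrarily small quasi-periodic potentials with any prescribed incommensurate frequencies, with the spectrum equal to a half-line.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Context}

A quantum particle in a disordered medium is described by a Schr\"odinger operator $H=-\Delta+V$ with a stationary potential. In the picture of Anderson and Mott, a critical energy $E_c$, the \emph{mobility edge}, divides the spectrum in two. On one side the spectrum is pure point with exponentially decaying eigenfunctions, which is called Anderson localization. On the other side it is absolutely continuous. A mobility edge differs from a band edge in that there is no spectral gap next to it, and the density of states is not expected to detect it. For the Anderson model, the smoothness of the integrated density of states through the mobility edge is Problem~12C in Simon's list \cite{S84}.

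For independent random potentials, a mobility edge has been established on Bethe lattices of large degree \cite{AL25}. On $\Z^d$, $d\ge3$, an interval of absolutely continuous spectrum at weak disorder is announced in \cite{O26}. In one dimension, Izrailev and Krokhin \cite{IK99} predicted mobility edges for correlated disorder on the basis of second order perturbation theory.

Rigorous results for stationary potentials in one dimension come mostly from the quasi-periodic theory. In the continuum, localization at low energies \cite{FSW90} can coexist with absolutely continuous spectrum at high energies \cite{E92}. On the lattice, coexistence was proved in \cite{A15,BK21,Z16}, and exact mobility edges for several analytic models were found in \cite{WXYZZ23}. In that setting, however, one expects Cantor spectrum, and hence an integrated density of states that is not even $C^1$. As noted in \cite{WXYZZ23}, the transition may simply take place across a gap.

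Much more regular behavior is possible when the sampling function is only required to be continuous. Avila and Damanik \cite{AD25} showed, for operators in $\ell^2(\Z)$, that a dense set of sampling functions gives finitely many gaps and a smooth integrated density of states. Their operators have a uniformly positive Lyapunov exponent and therefore no absolutely continuous spectrum. Here we obtain such regularity together with a complete metal--insulator transition.

We fix notation and recall some standard facts; see \cite{CL90}. Let $(T^x)_{x\in\R}$ be a continuous flow on a compact metric space $\Omega$, and let $\mu$ be an ergodic Borel probability measure. We call $\mu$ \emph{aperiodic} if it is not carried by a fixed point or a periodic orbit. For $v\in C(\Omega,\R)$, put
$$
V_\omega(x)=v(T^x\omega),\qquad H_\omega=-\frac{d^2}{dx^2}+V_\omega\quad\text{in }L^2(\R).
$$

First, $\sigma(H_\omega)$ is almost surely equal to a fixed set $\Sigma_v$.

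Second, the number of Dirichlet eigenvalues in $(-\infty,E]$ of $H_\omega$ on $[0,\ell]$, divided by $\ell$, converges almost surely to a continuous function $N_v(E)$. This is the \emph{integrated density of states}, and $\Sigma_v=\supp dN_v$.

Third, let $A_\omega(x,z)$ be the transfer matrix from $0$ to $x$ at energy $z\in\C$. The \emph{Lyapunov exponent} $L_v(z)=\inf_{x>0}x^{-1}\int\log\|A_\omega(x,z)\|\,d\mu$ is subharmonic \cite{CS83}. For $\Im z\ne0$, let $m_\pm=u_\pm'/u_\pm$, where $u_\pm$ is the solution that is square integrable at $\pm\infty$. The function $w_v(z)=\int m_+(0,z)\,d\mu$ is holomorphic in $\C_+$, and \cite{JM82,K84}
\begin{equation}\label{e.floquet}
\Re w_v=-L_v,\qquad \Im w_v(E+i0)=\pi N_v(E),\qquad \int\frac{d\mu}{\Im m_+(0,z)}=\frac{2L_v(z)}{\Im z}.
\end{equation}

\subsection{The Main Spectral Results}

\begin{theorem}\label{t.main}
Let $\mu$ be aperiodic, $\tilde v\in C(\Omega,\R)$, and $\varepsilon>0$. For every sufficiently large $E_c$, there is $v\in C(\Omega,\R)$ with $\|v-\tilde v\|_\infty<\varepsilon$ and the following properties:
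\begin{itemize}
\item[{\rm (a)}] $\Sigma_v$ is a union of finitely many non-degenerate closed intervals, one of which is a half-line containing $E_c$ in its interior;
\item[{\rm (b)}] $N_v$ and $L_v$ belong to $C^\infty(\R)$, and $N_v'(E_c)>0$;
\item[{\rm (c)}] $L_v(E)>0$ for every $E<E_c$, and for $\mu$-almost every $\omega$, the spectrum of $H_\omega$ in $(-\infty,E_c)$ is pure point with exponentially decaying eigenfunctions;
\item[{\rm (d)}] $L_v(E)=0$ for every $E\ge E_c$, and for every $\omega$, the spectrum of $H_\omega$ in $[E_c,\infty)$ is purely absolutely continuous.
\end{itemize}
\end{theorem}

\begin{remark}
(i) Aperiodicity is necessary, since periodic operators have no eigenvalues. No mixing or arithmetic assumption is made.
\\[2mm]
(ii) By (b) and (d), $L_v$ vanishes to infinite order at $E_c$. The localization length $1/L_v(E)$ is thus finite for all $E<E_c$ and diverges faster than any power of $(E_c-E)^{-1}$.
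\\[2mm]
(iii) To the best of our knowledge, properties (a)--(d) were not known to hold together for any ergodic Schr\"odinger operator on the line.
\\[2mm]
(iv) The proof uses a technique from \cite{AD25}. One adds constants along the columns of a Rokhlin tower in order to mollify the density of states, and iterates. The way we bound the number of gaps is also from that paper. Such perturbations will in general destroy absolutely continuous spectrum. The main new ingredient is Lemma~\ref{l.shadow}, which restores it exactly by a much smaller and almost local correction. Its proof is a Newton scheme built from squared solutions, a classical tool of inverse scattering \cite{Ka76}, and an almost analytic cutoff as in \cite{HS89}. Localization is obtained by eliminating double resonances, a strategy that goes back to \cite{FMSS85}.
\end{remark}

\subsection{The Mott Picture for Almost Periodic Potentials}

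The quasi-periodic results cited above leave the following question open.

\begin{question}
Can an almost periodic Schr\"odinger operator have a mobility edge in the interior of an interval of spectrum? If so, can its integrated density of states be smooth through the edge?
\end{question}

Both answers are positive, even for weak potentials and without any gaps.

\begin{theorem}\label{t.mott}
Let $\mu$ be aperiodic, and let $E_c>0$ and $\varepsilon>0$ be arbitrary. There is $v\in C(\Omega,\R)$ with $\|v\|_\infty<\varepsilon$ such that {\rm (a)--(d)} hold and $\Sigma_v$ is a half-line. In particular, there are such limit-periodic potentials, and there are such quasi-periodic potentials $v(\omega+x\alpha)$ for every $\alpha\in\R^d$, $d\ge2$, with rationally independent entries.
\end{theorem}

\section{Proofs}

After a rescaling, all potentials will be bounded by $1$. Unless stated otherwise, they carry the topology of locally uniform convergence. A prime denotes $d/dx$.

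\begin{definition}
For $\frac12\le r\le1$, let $\cH_r$ be the real Banach space of bounded holomorphic functions $q$ on $\{k:|k|^2>r\}$ with $q(\infty)=0$ and $q(-\bar k)=\overline{q(k)}$, with the supremum norm. By the Schwarz lemma, $|kq(k)|\le\|q\|$.

A \emph{curve} is a $C^1$ map $q:\R\to\cH_r$ with $q$ and $q'$ bounded. We write $\|q\|=\sup_x\|q(x)\|$ and $[q](x)=\|q(x)\|+\|q'(x)\|$, and we give curves the local $C^1$ topology. Put $m=ik+q$. The \emph{potential} and the \emph{defect} of $q$ are
$$
V(x)=\lim_{k\to\infty}2ikq(x,k)\in\R,\qquad \cE(q)=m'+m^2+k^2-V=q'+(2ikq-V)+q^2 .
$$
Thus $|V|\le2\|q\|$, and $\cE(q)$ takes values in $\cH_r$. The curve is \emph{exact} if $\cE(q)=0$.

An \emph{exact section} is a continuous map $q:\Omega\to\cH_r$ such that $q_\omega(x)=q(T^x\omega)$ is an exact curve for every $\omega$. The potentials of these curves come from a continuous sampling function.
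\end{definition}

\begin{remark}\label{r.basic}
(i) Let $q$ be exact with $\|q\|\le\frac1{100}$, and let $E=k^2>r$. Then $u=\exp\int_0^xm$ and $\bar u$ solve $-u''+Vu=Eu$, and $|u|^2\Im m$ is constant. Hence the transfer matrices at $E$ are bounded by a constant that depends only on $E$.
\\[2mm]
(ii) Let $q$ have potential $V$ and defect $f$. Let $b,c$ be scalar functions of $x$, and suppose that $b'+b^2+\zeta-V=\tilde f$ for some $\zeta\in\C$. Put $D=(m-b)^2/(\zeta-k^2)$, so that $D\to1$ as $k\to\infty$. Using $(m-b)'=-(m+b)(m-b)+\zeta-k^2+f-\tilde f$, one finds
\begin{equation}\label{e.identity}
\Big(\frac d{dx}+2m\Big)\big(c(D-1)\big)=(c'-2bc)D-(c'+2bc)+\frac{2c(m-b)(f-\tilde f)}{\zeta-k^2}.
\end{equation}
The middle term on the right does not depend on $k$.
\end{remark}

\begin{lemma}\label{l.shadow}
There is $a\ge1$ with the following property. Let $\frac12\le r<r+\sigma\le1$ and $0<\delta\le\sigma^a$. Then there is a map $\Pi$ from the curves in $\cH_r$ with $\|q\|\le\frac1{100}$ and $\|\cE(q)\|\le\delta$ to the exact curves in $\cH_{r+\sigma}$ such that:

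{\rm (a)} $\Pi$ commutes with translations, and $\Pi q=q$ if $q$ is exact.

{\rm (b)} $[\Pi q-q]\le\delta^{3/4}$.

{\rm (c)} If $0<\eta\le\delta$ and $[q-\tilde q](y)\le\eta$ for $|y-x|\le2\eta^{-1/1000}$, then $[\Pi q-\Pi\tilde q](x)\le\eta^{1/2}$. In particular, $\Pi$ is continuous.
\end{lemma}

\begin{proof}
Put $p=1000$ and $R=\delta^{-1/p}$. We first describe one Newton step, assuming only that $\|q\|\le\frac1{50}$ and that $f=\cE(q)$ obeys $\|f\|\le\delta$.

For $r<|\kappa|^2<r+\sigma$, let $b(x)=m(x,-\kappa)$ and $x_*=x+R\sgn\Im\kappa$. We claim that
\begin{equation}\label{e.decay}
\Big|\exp\Big(2\int_y^xb\Big)\Big|\le Ce^{-|\Im\kappa||x-y|}\quad\text{for $y$ between $x$ and $x_*$.}
\end{equation}
If $|\Im\kappa|\ge\frac1{10}$, this follows from $|\Re b-\Im\kappa|\le\frac1{50}$. Otherwise $|\Re\kappa|\ge\frac7{10}$ and $|\Im b+\Re\kappa|\le\frac1{50}$. The imaginary part of the equation for $b$ then gives
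$$
2\Re b=-(\log|\Im b|)'+2\Im\kappa\cdot\frac{-\Re\kappa}{\Im b}+O(\delta).
$$
The fraction is at least $\frac12$ and $R\delta\le1$, so \eqref{e.decay} follows by integration.

Define
$$
F(x,\kappa)=\frac{f(x,\kappa)}{(m(x,\kappa)-m(x,-\kappa))^2},\qquad c(x,\kappa)=\int_{x_*}^x\exp\Big(2\int_y^xb\Big)F(y,\kappa)\,dy.
$$
The function $F$ is holomorphic in $|\kappa|^2>r$ and is $O(\delta|\kappa|^{-3})$. By \eqref{e.decay},
\begin{equation}\label{e.c}
|c|\le\frac{C\delta}{|\Im\kappa|},\qquad c'-2bc=F-\tau,\qquad|\tau|\le C\delta e^{-R|\Im\kappa|}.
\end{equation}

Choose a smooth complex-valued function $\chi(\kappa)$, equal to $0$ for $|\kappa|^2\le r+\sigma/4$ and to $1$ for $|\kappa|^2\ge r+\sigma/2$, with
\begin{equation}\label{e.chi}
|\bar\partial\chi|\le C\sigma^{-p-1}|\Im\kappa|^p .
\end{equation}
Explicitly, write $\kappa^2=e^{t+i\vartheta}$ with $|\vartheta|\le\pi$, and take $\chi=\chi_0(t)+\chi_1(\vartheta)\sum_{j=1}^p\chi_0^{(j)}(t)(i\vartheta)^j/j!$. Here $\chi_0$ is a radial cutoff at scale $\sigma$, and $\chi_1\in C_c^\infty(-1,1)$ equals $1$ near $0$. Let $D$ be as in Remark~\ref{r.basic}(ii), with $\zeta=\kappa^2$. For $|k|^2>r+\sigma$, put
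$$
h(x,k)=\frac1\pi\int_\C2\kappa\,c\,(D-1)\,\bar\partial\chi\,d^2\kappa .
$$
Then $h(x,\infty)=0$ and $[h]\le\Gamma\delta$, where $\Gamma=C\sigma^{-p-2}$.

As a function of $\kappa$ in $|\kappa|^2>r$, the product $2\kappa FD$ has residue $f(x,k)$ at $\kappa=k$. It has no other pole, since $m-b$ vanishes at $\kappa=-k$, and it is $O(|\kappa|^{-2})$ at infinity. The Stokes and residue theorems give
$$
\frac1\pi\int_\C2\kappa FD\,\bar\partial\chi\,d^2\kappa=\frac1{2\pi i}\oint_{|\kappa|^2=r+\sigma/2}2\kappa FD\,d\kappa=-f(x,k).
$$
Moreover, $|\Im\kappa|^pe^{-R|\Im\kappa|}\le CR^{-p}=C\delta$. Thus \eqref{e.identity}, \eqref{e.c}, and \eqref{e.chi} yield
$$
h'+2mh=-f+(\text{a function of $x$ alone})+O(\Gamma\delta^2).
$$
This remains true if we replace $h$ by $\frac12\big(h(k)+\overline{h(-\bar k)}\big)$, which lies in $\cH_{r+\sigma}$. The defect of $q+h$ equals $f+h'+2mh+h^2$ up to a function of $x$ alone, and it vanishes at $k=\infty$. After enlarging the constant in $\Gamma$, we therefore have
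$$
\|\cE(q+h)\|\le\Gamma^2\delta^2 .
$$

The step commutes with translations, and $h=0$ if $f=0$. It is also local and Lipschitz. Suppose that $q$ and $\tilde q$ both satisfy the assumptions of the step, and that $[q-\tilde q]\le\eta$ on $[x-R,x+R]$. Then $F$ changes by $O(\eta)$ on this interval, and the exponential in \eqref{e.decay} changes by at most $CR\eta e^{-|\Im\kappa||x-y|}$. As $R\delta\le1$, both $c(x)$ and $c'(x)$ change by at most $C\eta/|\Im\kappa|$. Enlarging $\Gamma$ once more,
\begin{equation}\label{e.lip}
[(q+h)-(\tilde q+\tilde h)](x)\le\Gamma\eta .
\end{equation}

Now iterate, using $\sigma_j=2^{-j-1}\sigma$ and $\delta_j=\delta^{(3/2)^j}$ at step $j\ge0$. If $a$ is large, then $\Gamma_j\le\delta_j^{-1/10}$ for all $j$. So the defect after step $j$ is at most $\delta_{j+1}$, we have $[h_j]\le\delta_j^{9/10}$, and the norms stay below $\frac1{50}$. The limit $\Pi q$ is exact and satisfies (a) and (b).

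For (c), let $J$ be minimal with $\delta_J\le\eta$. The steps $j<J$ have total range $\sum_{j<J}\delta_j^{-1/p}\le2\eta^{-1/p}$, and $\prod_{j<J}\Gamma_j\le\eta^{-3/10}$. The later steps move each curve by at most $2\eta^{9/10}$. By \eqref{e.lip}, $[\Pi q-\Pi\tilde q](x)\le\eta^{7/10}+4\eta^{9/10}\le\eta^{1/2}$.
\end{proof}

Next we show that reflection can be created at any energy below $r$.

\begin{lemma}\label{l.reflect}
Let $\mu$ be aperiodic, let $q$ be an exact section in $\cH_r$ with $\|q\|<\frac1{100}$, and let $r<r+\sigma\le1$. Given finitely many bounded open intervals in $(-\infty,r)$, there are exact sections in $\cH_{r+\sigma}$, arbitrarily close to $q$, whose Lyapunov exponent is positive on a set of positive measure in each of these intervals.
\end{lemma}

\begin{proof}
For an open interval $J$, let $\mathcal R(J)$ be the set of potentials $|V|\le1$ that are reflectionless on $J$. This means that $m_+(0,\cdot)|_{\C_+}$ and $m_-(0,\cdot)|_{\C_-}$ continue each other holomorphically across $J$. The continuation has positive imaginary part. The set $\mathcal R(J)$ is translation invariant. By Montel's theorem it is weak-$*$ compact, and $V\mapsto m_+(0,E)\in\C_+$ is continuous on it for each $E\in J$. As in Remark~\ref{r.basic}(i), the transfer matrices at $E$ are bounded uniformly on $\mathcal R(J)$.

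Kotani's theorem \cite{K84} says that if $L=0$ almost everywhere on $J$, then $V_\omega\in\mathcal R(J)$ almost surely, and hence for all $\omega\in\supp\mu$. Fix a non-periodic point $\omega_0\in\supp\mu$. It suffices to arrange that $V_{\omega_0}\notin\mathcal R(J)$. This is an open condition, so we may treat the intervals one at a time.

Suppose then that $V=V_{\omega_0}\in\mathcal R(J)$, and fix $E\in J$. Since $E\in\sigma(H_{\omega_0})$, we have $|E|<r$. Let $b=m_+(\cdot,E)$ and $u=\exp\int_0^xb$. The functions $|u|$, $|b|$, and $\Im b$ are bounded above and away from zero. Apply \eqref{e.identity} with $\zeta=E$ and $c=u^2$, and symmetrize. This gives a curve $h$ in $\cH_r$ with
$$
h'+2mh=W,\qquad W=-(u^2)'-(\bar u^2)'.
$$
So $q_{\omega_0}+th$ has potential $V+tW$ and defect $t^2h^2$. For small $t>0$, Lemma~\ref{l.shadow} provides an exact curve $q_t$ in $\cH_{r+\sigma/2}$ with $[q_t-q_{\omega_0}]=O(t)$ and potential $V_t=V+tW+O(t^{3/2})$.

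We claim that $V_t\notin\mathcal R(J)$ for small $t$. Otherwise, along a sequence $t\to0$, the corresponding functions $b_t,u_t$ are uniformly bounded, and $\|b_t-b\|_\infty\to0$. Fix $\beta>0$. Variation of constants gives $|u_t-u|\le C\beta+o(1)$ on $[0,\beta/t]$. We also have
$$
\Im\int_0^XWu^2=2\int_0^X|u|^4\Im b+O(1)\ge c_0X-C
$$
with $c_0>0$. Integrating the identity $((b_t-b)uu_t)'=(V_t-V)uu_t$ over $[0,\beta/t]$ now gives $o(1)\ge c_0\beta-C\beta^2$. This is false for small $\beta$, and the claim follows.

Let $g=q_t-q_{\omega_0}$. On the arc $\{T^x\omega_0:|x|\le X\}$, define $Y(T^x\omega_0)=g(x)+g'(x)$. By Dugundji's theorem, $Y$ extends to a continuous $\cH_{r+\sigma/2}$-valued function on $\Omega$ with the same bound. Put $\hat g(\omega)=\int_0^\infty e^{-y}Y(T^{-y}\omega)\,dy$. Then $\hat g+\hat g'=Y$ along orbits, so the curves $(q+\hat g)_\omega$ have defect $O(t)$, uniformly in $X$. Applying $\Pi$ along each orbit produces an exact section in $\cH_{r+\sigma}$ within $O(t^{3/4})$ of $q$. As $X\to\infty$, its curve through $\omega_0$ converges to $\Pi q_t=q_t$. For large $X$, its potential at $\omega_0$ therefore lies outside $\mathcal R(J)$.
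\end{proof}

We now introduce slowly varying energy shifts. Let $q$ be an exact curve in $\cH_r$ with potential $V$ and $\|q\|\le\frac1{100}$. Let $s\in C^1(\R,\R)$ obey $|s|\le\epsilon\le10^{-3}$ and $|s'|\le\beta\epsilon$, with $\beta\le1$. Put
$$
k_s=k\sqrt{1-s(x)/k^2},\qquad q^s(x,k)=i(k_s-k)+q(x,k_s).
$$
This is a curve in $\cH_{r+2\epsilon}$ with potential $V+s$ and defect $-s'(\partial_km)(x,k_s)/(2k_s)$. In particular, it is exact if $s$ is constant. Cauchy's estimate gives
\begin{equation}\label{e.mod}
\|q^s\|\le\|q\|+\epsilon,\qquad\|\cE(q^s)\|\le C\beta,\qquad[q^s-\tilde q^s]\le C[q-\tilde q].
\end{equation}

\begin{definition}
Given $0<\epsilon_0\le10^{-3}$ and an integer $K_0$, always assumed to be sufficiently large in terms of $\epsilon_0$, let
$$
\epsilon_n=2^{-n}\epsilon_0,\qquad r_n=1-4\epsilon_n,\qquad K_n=K_0^{2^n},\qquad\theta_n=2^{-6n}.
$$
Fix a smooth probability density that is positive exactly on $(-1,1)$. Let $\rho_n$ and $\phi_n$ be its rescalings to $(-\epsilon_n,\epsilon_n)$ and $(-K_n^{1/2},K_n^{1/2})$, and let $\pi_n=\rho_{n+1}*\rho_{n+2}*\cdots$. The set $\mathcal S_n=\{\phi_n*\xi:\|\xi\|_\infty\le\epsilon_n\}$ is compact in the local $C^1$ topology.

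Let $\PP_n$ be the law of $s=\phi_n*\xi$ for the following stationary process $\xi$. With probability $\theta_n$, $\xi$ is a single constant with density $\rho_n$. Otherwise, $\R$ is cut into intervals of length $K_n$ by a uniformly shifted grid, and $\xi$ takes independent values with density $\rho_n$ on these intervals. Deleting the $2K_n^{1/2}$-neighborhood of the grid leaves intervals that we call \emph{cores}. In the first case, $\R$ is the only core.

For $n\ge1$, $s\in\mathcal S_n$, and an exact curve $q$ in $\cH_{r_{n-1}}$ with $\|q\|<\frac1{100}-2\epsilon_{n-1}$, put
$$
\Phi_n(q,s)=\Pi(q^s).
$$
Here $\Pi$ is taken with $r=r_{n-1}+2\epsilon_n$, $\sigma=\epsilon_n$, and $\delta=K_n^{-1/3}$, which \eqref{e.mod} allows.
\end{definition}

The map $\Phi_n$ is continuous and commutes with translations. Its values are exact curves in $\cH_{r_n-\epsilon_n}$ of norm less than $\frac1{100}-2\epsilon_n$. The potential $W$ of $\Phi_n(q,s)$ obeys
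\begin{gather}
\|W-V\|_\infty\le\epsilon_n+2K_n^{-1/4}<\epsilon_n+\epsilon_{n+1},\label{e.size}\\
|W-V-t|\le2K_n^{-200}\quad\text{on a core where $\xi=t$.}\label{e.core}
\end{gather}
To see \eqref{e.core}, compare $q^s$ with the exact curve $q^t$, using Lemma~\ref{l.shadow}(c) with $\eta=K_n^{-400}$.

The random shifts can be imitated by the given flow. The following is a version for flows of the tower argument in \cite{AD25}.

\begin{lemma}\label{l.tower}
Let $\mu$ be aperiodic. For $\zeta\in C(\Omega,[-\epsilon_n,\epsilon_n])$, let $s_\omega\in\mathcal S_n$ be the convolution of $\phi_n$ with $x\mapsto\zeta(T^x\omega)$. Then $\mu\times\PP_n$ is a weak limit of laws of such pairs $(\omega,s_\omega)$.
\end{lemma}

\begin{proof}
By the Rokhlin lemma for flows \cite{L75}, for each $M$ there is a set $B$ such that the sets $T^xB$, $0\le x<M$, are disjoint and have a union of measure greater than $1-1/M$. On this union, $\mu$ is the product of a measure $\mu_B$ on $B$ and Lebesgue measure. The measure $\mu_B$ is non-atomic because orbits are null sets.

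Partition $B$ into finitely many sets $B_i$ such that $T^xB_i$ has diameter less than $1/M$ for $0\le x\le M$. On each $B_i$ of positive measure, choose a measurable map $\omega\mapsto\xi_\omega$ that sends normalized $\mu_B$ to the law of $\xi$. Put $\zeta(T^x\omega)=\xi_\omega(x)$ on the tower and $\zeta=0$ elsewhere.

Consider continuous test functions $F_1(\omega)F_2(s)$, where $F_2$ depends only on the restriction of $s$ to a bounded interval. On each level $T^xB_i$, the function $F_1$ is constant up to $o(1)$. The mean of $F_2$ on this level is $\int F_2\,d\PP_n$, unless $x$ is within a fixed distance of $0$ or $M$. This gives the required convergence as $M\to\infty$, with measurable $\zeta$. Finally, approximate $\zeta$ in $L^1(\mu)$ by continuous functions with the same bound.
\end{proof}

For a compact interval $Q$, let $\sigma_Q$ be the Dirichlet spectrum on $Q$, and let $n_Q(E)=\#(\sigma_Q\cap(-\infty,E])$. We have $n_Q(E)\le|Q|\sqrt{(E+1)_+}/\pi$, and cutting $Q$ in two changes $n_Q(E)$ by at most one. Consequently,
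\begin{equation}\label{e.bracket}
\Big|\int n_Q(E)\,d\mu-|Q|N_v(E)\Big|\le1 .
\end{equation}
We also put $G_v(\ell,E)=\int\|A_\omega(\ell,E)\|\,d\mu$. Convolutions of $N_v$, $L_v$, and $G_v$ are taken in the variable $E$.

\begin{definition}
For $n\ge1$ and $\ell=K_n^{1/2}$, the \emph{near intervals} are $[0,\ell]$, $[-\ell,0]$, and $[-\ell,\ell]$. The \emph{far intervals} are $\pm[3K_n,j]$, where $j$ is an integer with $K_n^{3/2}\le j\le K_n^3$. We consider three open conditions on a potential.
\begin{itemize}
\item[$(A_n)$] Its oscillation on $[-K_n^{3/4},K_n^{3/4}]$ is less than $K_n^{-100}$.
\item[$(B_n)$] If $Q$ is near and $Q'$ is far, then $\dist(\sigma_Q\cap(-\infty,2],\sigma_{Q'})>K_n^{-20}$.
\item[$(C_n)$] For $Q=[0,K_n^{3/2}]$ and every $E\le2$, fewer than $\theta_n|Q|$ points of $\sigma_Q$ lie in $[E-2/K_n,E+2/K_n]$.
\end{itemize}
\end{definition}

\begin{lemma}\label{l.random}
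Let $q$ be an exact section in $\cH_{r_{n-1}}$ with $\|q\|<\frac1{100}-2\epsilon_{n-1}$ and sampling function $v$. Let $(\omega,s,s^+)$ have law $\mu\times\PP_n\times\PP_{n+1}$. Denote the potentials of $\Phi_n(q_\omega,s)$ and $\Phi_{n+1}(\Phi_n(q_\omega,s),s^+)$ by $W$ and $W^+$.

{\rm (a)} Each of the following fails with probability less than $2\theta_n$: condition $(A_n)$ for $W-V_\omega$, condition $(B_n)$ for $W^+$, and condition $(C_n)$ for $W$.

{\rm (b)} For $Q=[0,K_n^{3/2}]$ and $E\le3$, the counting function of $W$ obeys
$$
\big||Q|^{-1}\EE\,n_Q(E)-\rho_n*N_v(E)\big|\le CK_n^{-1/2}.
$$

{\rm (c)} For $\ell\ge1$ and $|E|\le3$, the transfer matrix of $W$ obeys
$$
\EE\|A(\ell,E)\|\ge\max\big\{\theta_n\,\rho_n*G_v(\ell,E),\ \rho_n*G_v(\ell,E)-e^{C\ell}K_n^{-1/2}\big\}.
$$
\end{lemma}

\begin{proof}
Write $K=K_n$. A given interval of length $\ell$ fails to lie in a single core with probability $O((\ell+K^{1/2})/K)$.

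(a) The statement about $(A_n)$ follows from \eqref{e.core}. For the other two conditions, discard the constant case of $\PP_n$, which has probability $\theta_n$. We show that the remaining probability of failure is less than $\theta_n$.

Consider $(B_n)$. Outside an event of probability $O(K^{-1/2})$ that depends only on the grids, the near intervals lie in one core of $s$ and in one core of $s^+$. Let $t$ and $t^+$ be the values on these cores, and condition on everything except $t$. By \eqref{e.core},
$$
W^+=V_\omega+t+t^++O(K^{-200})\quad\text{on the near intervals.}
$$
Replacing $t$ by $0$ does not alter $s$ on $|x|>K+K^{1/2}$. By Lemma~\ref{l.shadow}(c), it alters $\Phi_n(q_\omega,s)$ by at most $K^{-200}$ on $|x|\ge2K$. By \eqref{e.mod} and Lemma~\ref{l.shadow}(c) again, it alters $W^+$ by $O(K^{-100})$ on $|x|\ge3K$.

So, up to errors $O(K^{-100})$, the near eigenvalues move with $t$ at unit speed while the far eigenvalues stay fixed. There are $O(K^7)$ pairs consisting of a near and a far eigenvalue below $3$. The conditional probability of failure is thus $O(K^{7}K^{-20}/\epsilon_n)$.

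Consider $(C_n)$. The interval $Q$ contains at most $K^{1/2}$ complete cores $Q_i$, and the rest of $Q$ has length $O(K)$. Let $t_i$ be the value of $\xi$ on $Q_i$, and let $E_{ij}$ be the eigenvalues below $5$ of $V_\omega$ on $Q_i$. By cutting and \eqref{e.core}, the count in $(C_n)$ is at most $M+O(K)$, where $M$ is the largest number of points $E_{ij}+t_i$ in an interval of length $5/K$. Now $M^2$ is at most the number of ordered pairs of these points within distance $5/K$. Separating pairs from the same core and from different cores, we get
$$
\EE M^2\le K^{5/2}+CK^3/(K\epsilon_n)\le CK^{5/2}.
$$
By Markov's inequality, the probability of failure is $O(K^{-1/4}/\theta_n)$.

(b) In the constant case, use \eqref{e.bracket} directly. Otherwise, decompose $Q$ as above and use \eqref{e.core}. On each core, average over $\omega$ by \eqref{e.bracket} and then over $t_i$. The energy error $2K^{-200}$ is negligible, since $\rho_n*N_v$ is Lipschitz on $(-\infty,4]$ with constant $C/\epsilon_n$.

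(c) The first bound is the contribution of the constant case, in which $W=V_\omega+t$ exactly. For the second, note that the transfer matrix is bounded by $e^{C\ell}$ and is $e^{C\ell}$-Lipschitz in the potential. Then apply \eqref{e.core} on the event that $[0,\ell]$ lies in a core.
\end{proof}

\begin{lemma}\label{l.loc}
Let $v_n\to v$ in $C(\Omega,[-\frac1{50},\frac1{50}])$, and write $V_n(x)=v_n(T^x\omega)$. Suppose that for every $n\ge1$, each of the following fails on a set of measure less than $2\theta_n$: condition $(A_n)$ for $V_n-V_{n-1}$, condition $(B_n)$ for $V_{n+1}$, and condition $(C_n)$ for $V_n$. Suppose also that $L=L_v$ is continuous on $\overline{\C_+}$ and positive on $(-\infty,1)$. Then, almost surely, the spectrum of $H_\omega$ in $(-\infty,1)$ is pure point with exponentially decaying eigenfunctions.
\end{lemma}

\begin{proof}
All spectra below refer to $V=V_\omega$.

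\emph{Eigenvalues do not cluster.} Call an interval $Q$ of length $K_n^{3/2}$ good if, for every $E\le1$, at most $\theta_n|Q|$ points of $\sigma_Q$ lie within $1/K_n$ of $E$. Since $K_n^{3/2}=K_{n+1}^{3/4}$, the conditions $(C_n)$ and $(A_j)$, $j>n$, imply that $[0,K_n^{3/2}]$ is good. So it is bad with probability at most $3\theta_n$.

Apply the maximal ergodic inequality to the time $\pm K_n^{3/2}$ maps, and then the Borel--Cantelli lemma. Almost surely, for all large $n$ and all $j$, at most $\theta_n^{1/2}j$ of the first $j$ consecutive intervals of length $K_n^{3/2}$ on either side of $0$ are bad. By cutting, if $\ell\ge K_n^2$ and $Q\subset[-\ell,\ell]$, then at most $C2^{-3n}\ell$ points of $\sigma_Q$ lie within $1/K_n$ of any $E\le1$. Given $\eta\in[\ell^{-100},\frac12]$, we use the largest $n$ with $K_n\le\eta^{-1/200}$ and obtain
\begin{equation}\label{e.cluster}
\#(\sigma_Q\cap[E-\eta,E+\eta])\le C_\omega\,\ell\,|\log\eta|^{-3}.
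\end{equation}
(If there is no sufficiently large such $n$, then $\eta$ is bounded below and \eqref{e.cluster} is trivial.)

\emph{Non-resonance implies growth.} We may assume that $\omega$ is generic for $\mu$ in both time directions. Let $\varphi_Q(z)$ be the value at the right endpoint of $Q$ of the solution with value $0$ and derivative $1$ at the left endpoint. Fix any $E<1$, and consider intervals $Q=\pm[x_0,\ell]$ with $\ell\to\infty$ and $0\le x_0=o(\ell)$. We claim that
\begin{equation}\label{e.growth}
\ell^{-1}\log|\varphi_Q(E)|\to L(E),\quad\text{provided that }\dist(E,\sigma_Q)\ge\ell^{-100}.
\end{equation}

For $z=E+iy$ with $y>0$, the number $\varphi_Q(z)$ equals $\exp\int_Qm_--\exp\int_Qm_+$, divided by the value of $m_--m_+$ at the left endpoint. The functions $m_\pm(0,z)$ are continuous on $\Omega$ and nowhere equal, and their real parts have means $\mp L(z)\ne0$. Thus $\ell^{-1}\log|\varphi_Q(z)|\to L(z)$. Since $\varphi_Q$ is entire of order $\frac12$ with zero set $\sigma_Q$, we have
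\begin{align*}
0\le\frac1\ell\log\frac{|\varphi_Q(E+iy)|}{|\varphi_Q(E)|}&=\frac1{2\ell}\sum_{E'\in\sigma_Q}\log\Big(1+\frac{y^2}{(E-E')^2}\Big)\\
&\le Cy^2+C_\omega\sum_{j\ge1}j^{-3}\log(1+4^{j+1}y^2).
\end{align*}
Here we applied \eqref{e.cluster} on dyadic shells. The right-hand side tends to $0$ with $y$, which proves \eqref{e.growth}.

Each entry of the transfer matrix is entire of order $\frac12$ with real zeros, so $\|A_\omega(x,E)\|\le2\|A_\omega(x,E+iy)\|$. This gives the upper bound of \cite{CS83}:
\begin{equation}\label{e.upper}
\limsup_{|x|\to\infty}|x|^{-1}\log\|A_\omega(x,E)\|\le L(E).
\end{equation}

\emph{Generalized eigenfunctions decay.} Let $\psi\ne0$ be a polynomially bounded solution at an energy $E<1$. We claim that for all large $n$, the energy $E$ is within $K_n^{-50}$ of the spectrum of a near interval.

Suppose that this fails along a sequence of lengths $\ell=K_n^{1/2}$. The Dirichlet Green function of $[-\ell,\ell]$ then has a diagonal value $g=O(\ell^{100})$ at $0$. Expanding $\psi$ in the solutions that vanish at $\pm\ell$ gives
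$$
|\psi(0)|\le|g|\Big(\frac{|\psi(\ell)|}{|\varphi_{[0,\ell]}(E)|}+\frac{|\psi(-\ell)|}{|\varphi_{[-\ell,0]}(E)|}\Big).
$$
By \eqref{e.growth}, $\psi(0)=0$. But then $\psi(\ell)=\psi'(0)\varphi_{[0,\ell]}(E)$ grows exponentially along the sequence. This contradiction proves the claim.

Almost surely, $(A_n)$ and $(B_n)$ hold for all large $n$. Since $K_n^3=K_{n+2}^{3/4}$, the difference $V-V_{n+1}$ is then constant up to $O(K_n^{-400})$ on all near and far intervals. The claim and $(B_n)$ show that $E$ has distance at least $K_n^{-21}$ from the spectrum of every far interval.

The ranges $[K_n^{3/2},K_n^3]$ cover all large integers $j$, and $K_n\le j^{2/3}$ in each of them. Furthermore, $\|A_\omega(\pm j,E)\|\ge e^{-CK_n}|\varphi_{\pm[3K_n,j]}(E)|$. Hence \eqref{e.growth} and \eqref{e.upper} give $j^{-1}\log\|A_\omega(\pm j,E)\|\to L(E)>0$. By Ruelle's deterministic Oseledets theorem \cite{R79}, every solution then either decays or grows exponentially at each end. So $\psi$ decays exponentially. Spectrally almost every energy admits a polynomially bounded solution \cite{CL90}, and the lemma follows.
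\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.main}]
\emph{Preparation.} Averaging over short orbit segments, we may assume that $\tilde v$ has a continuous derivative along the flow. Write $E_c=\lambda^2$, and replace $T^x$ by $T^{x/\lambda}$ and $\tilde v$ by $\lambda^{-2}\tilde v$. We must now place the mobility edge at $1$, and we may change the sampling function by less than $\varepsilon\lambda^{-2}$.

For the rescaled potentials $s(x)=\tilde v(T^x\omega)$, the curves $i(k_s-k)$ lie in $\cH_{1/2}$. They have potential $s$, norm $O(\lambda^{-2})$, and defect $O(\lambda^{-3})$. Lemma~\ref{l.shadow} yields an exact section $q_*$ in $\cH_{3/4}$ whose sampling function is within $O(\lambda^{-9/4})$ of $\tilde v$. For all large $\lambda$, this error is less than $\varepsilon\lambda^{-2}/2$, and $\|q_*\|<\frac1{200}$. Fix $\epsilon_0\le\min\{10^{-3},\varepsilon\lambda^{-2}/10\}$, and then fix $K_0$.

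\medskip

\emph{The induction.} We construct exact sections $q_n$ in $\cH_{r_n}$ with sampling functions $v_n$. Write $\Sigma_n,N_n,L_n,G_n$ for the associated objects, and let $S_n=\Sigma_n+[-\epsilon_{n+1},\epsilon_{n+1}]$. For $n\ge0$ we require
\begin{equation}\label{e.i1}
\|q_n\|<\tfrac1{100}-2\epsilon_n,\qquad\gamma_n:=\min_{[-1,r_n]}\pi_n*L_n>0 .
\end{equation}
Once $q_n$ is chosen, we fix $\ell_n\ge\max\{2^{n+1},\gamma_n^{-2}\}$. For $n\ge1$ we require
\begin{gather}
\|v_n-v_{n-1}\|_\infty<\epsilon_n+\epsilon_{n+1},\qquad S_{n-1}\subset S_n,\label{e.i2}\\
\|N_n-\rho_n*N_{n-1}\|_{L^1(-3,3)}<K_n^{-1/3},\label{e.i3}
\end{gather}
and, for $|E|\le3$ and $\ell\in\{\ell_0,\dots,\ell_{n-1}\}$,
\begin{equation}\label{e.i4}
G_n>\max\big\{\tfrac12\theta_n\,\rho_n*G_{n-1},\ \rho_n*G_{n-1}-2e^{C\ell}K_n^{-1/2}\big\}.
\end{equation}
Finally, for $n\ge1$, each of the following must fail with probability less than $2\theta_j$, where $j$ is the index of the condition:
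\begin{itemize}
\item[(P)] $(A_n)$ for $V_n-V_{n-1}$, $(C_n)$ for $V_n$, and, if $n\ge2$, $(B_{n-1})$ for $V_n$, all with respect to $\mu$;
\item[(P$^+$)] $(B_n)$ for the potential of $\Phi_{n+1}(q_{n,\omega},s^+)$, with respect to $\mu\times\PP_{n+1}$.
\end{itemize}

The density $\pi_n$ is positive on $(-\epsilon_{n+1},\epsilon_{n+1})$. So $\gamma_n>0$ can be achieved by applying Lemma~\ref{l.reflect} to the intervals of a fine partition of $(-2,r_n)$. Doing this to $q_*$ gives $q_0$. We make the change in the sampling function smaller than $\epsilon_1$.

Suppose that $q_{n-1}$ has been chosen. With $s_\omega$ from Lemma~\ref{l.tower}, put
$$
\hat q(\omega)=\Phi_n(q_{n-1,\omega},s_\omega)(0).
$$
Since $\Phi_n$ is continuous and commutes with translations, $\hat q$ is an exact section in $\cH_{r_n-\epsilon_n}$. It obeys the norm bound in \eqref{e.i1} and, by \eqref{e.size}, the one in \eqref{e.i2}. We check the other requirements, except $\gamma_n>0$, when the law of $(\omega,s_\omega)$ is close enough to $\mu\times\PP_n$.

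The events of failure in (P) and (P$^+$) are closed. In the limit, their probabilities obey the required strict bounds by Lemma~\ref{l.random}(a) and by (P$^+$) at level $n-1$. So (P) and (P$^+$) hold.

The functions $n_Q\in L^1(-3,3)$ and $\|A(\ell,\cdot)\|\in C[-3,3]$ depend continuously on the potential. Thus \eqref{e.i3} follows from Lemma~\ref{l.random}(b) and \eqref{e.bracket}, and \eqref{e.i4} follows from Lemma~\ref{l.random}(c).

For $E\in S_{n-1}$, having spectrum in $(E-\epsilon_{n+1}/2,E+\epsilon_{n+1}/2)$ is an open condition on the potential. It has positive probability under $\mu\times\PP_n$, because of the constant case. Apply this to a finite $\epsilon_{n+1}/2$-dense subset of $S_{n-1}\cap(-\infty,1]$. Since $[1,\infty)$ lies in the spectrum by Remark~\ref{r.basic}(i), we get $S_{n-1}\subset S_n$.

For the same reasons, all these properties survive a sufficiently small uniform perturbation of $\hat q$. Lemma~\ref{l.reflect} provides such a perturbation $q_n$ in $\cH_{r_n}$ with $\gamma_n>0$. This completes the induction.

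By \eqref{e.i2}, the uniform limit $v=\lim v_n$ exists and obeys $\|v-\tilde v\|_\infty<\varepsilon\lambda^{-2}$. It remains to verify (a)--(d).

\medskip

\emph{Absolutely continuous spectrum.} For $E\ge1$, the bound in Remark~\ref{r.basic}(i) is independent of $n$. So for every $\omega$, all solutions of $H_\omega u=Eu$ are bounded. Hence $L_v=0$ on $[1,\infty)$, and this half-line lies in the spectrum. The spectrum is purely absolutely continuous on the set of energies at which all solutions are bounded \cite{S96}. This proves (d).

\medskip

\emph{Smoothness.} We have $\pi_n*N_n-\pi_{n-1}*N_{n-1}=\pi_n*(N_n-\rho_n*N_{n-1})$. By \eqref{e.i3}, the $j$-th derivative of this function on $(-\infty,2)$ is at most $C_j\epsilon_{n+1}^{-j-1}K_n^{-1/3}$, which is summable in $n$. Also $\pi_n*N_n\to N_v$, because $v_n\to v$ uniformly. So $N_v$ is $C^\infty$ on $(-\infty,2)$.

Since $L_v$ is non-negative and upper semicontinuous, $L_v(z)\to0$ as $z$ approaches $(1,\infty)$. By \eqref{e.floquet} and Schwarz reflection, $N_v$ is real-analytic there. Thus $\Im w_v$ has smooth boundary values on all of $\R$, and $w_v$ is $C^\infty$ on $\overline{\C_+}$. The subharmonic function $L_v$ is even in $\Im z$ and is the limit of its averages over small discs. It therefore equals $-\Re w_v$ on $\R$ as well, so $L_v$ is $C^\infty$ on $\overline{\C_+}$.

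The inequality of Deift and Simon \cite{DS83} states that $(N_v^2)'\ge\pi^{-2}$ almost everywhere on $\{L_v=0\}$. By continuity, $N_v'(1)>0$. This proves (b), and it shows that $1$ is an interior point of $\Sigma_v$.

\medskip

\emph{The spectrum.} The set $S_0$ has finitely many components, all non-degenerate. By \eqref{e.i2}, the sets $S_n$ increase, and each point of $\Sigma_n$ is within $\epsilon_{n+1}$ of $S_{n-1}$. Thus each component of $S_n$ contains a component of $S_{n-1}$, and hence one of $S_0$. Since $\Sigma_n\to\Sigma_v$ in the Hausdorff distance, $\Sigma_v$ is the closure of $\bigcup_nS_n$. So each component of $\Sigma_v$ contains a component of $S_0$. This proves (a).

\medskip

\emph{Positivity of the Lyapunov exponent.} Let $E\in[-1,1)$; lower energies are outside the spectrum. Take $n$ large, so that $E\le r_n$, and put $\ell=\ell_n$ and $J=\lceil2\log_2\ell\rceil>n$. Then $K_J\ge e^{\ell^2}$. Use the first bound in \eqref{e.i4} at the levels $n+1,\dots,J$ and the second bound at all later levels. This gives
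$$
G_v(\ell,E)\ge2^{-7J^2}\,\pi_n*G_n(\ell,E)-1 .
$$
By Jensen's inequality, $\pi_n*G_n(\ell,E)\ge\exp(\ell\,\pi_n*L_n(E))\ge e^{\sqrt\ell}$. Therefore
\begin{equation}\label{e.unbounded}
\sup_{\ell>0}G_v(\ell,E)=\infty .
\end{equation}

Suppose that $L_v(E)=0$. Smoothness gives $L_v(E+iy)\le Cy$, which allows us to run Kotani's argument \cite{K84} at this single energy. Normalize the solution $u=u_+$ at $E+iy$ by $\Im(u'\bar u)(0)=1$. The function $\Im(u'\bar u)=|u|^2\Im m_+$ is decreasing. So \eqref{e.floquet} gives $\int|u(x)|^2\,d\mu\le C$ for all $x\ge0$ and $0<y\le1$. Since $|u'(x)|^2\le C\int_x^{x+1}|u|^2$, the vector $U=(u,u')$ obeys a bound of the same kind.

For fixed $\ell$, we have $A_\omega(\ell,E+iy)\to A_\omega(\ell,E)$ uniformly in $\omega$ as $y\to0$. Hence $\int|A_\omega(\ell,E)U(0)|^2\,d\mu\le C$ for small $y$, with $C$ independent of $\ell$. The real matrix with columns $\Re U(0)$ and $\Im U(0)$ has determinant one, so
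$$
\|A_\omega(\ell,E)\|\le|A_\omega(\ell,E)U(0)|\,|U(0)| .
$$
The Cauchy--Schwarz inequality now gives $G_v(\ell,E)\le C$ for all $\ell$, contrary to \eqref{e.unbounded}. Thus $L_v>0$ on $(-\infty,1)$. Together with (P) and Lemma~\ref{l.loc}, this proves (c).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.mott}]
For $\tilde v=0$, we may take $q_*=0$ in the preceding proof, whatever the value of $\lambda>0$. Then $\|v_0\|_\infty<\epsilon_1$, so $\Sigma_0$ has Hausdorff distance less than $\epsilon_1$ from $[0,\infty)$. Hence $S_0$ is connected, and so is $\Sigma_v$. For the last statement, take a minimal translation flow on a solenoid, or the flow $T^x\omega=\omega+x\alpha$ on $\R^d/\Z^d$, with Haar measure.
\end{proof}

\begin{remark}
Exact curves are bounded solutions of the analytic differential equation $\cE(q)=0$ in $\cH_r$, so they extend boundedly to a complex strip of fixed width. By Montel's theorem, the potentials $V_\omega$ in both theorems are therefore real-analytic in $x$. This agrees with Marchenko's theory of potentials that are reflectionless on a half-line \cite{HMR16,M91}. Transversally to the flow we obtain only continuity. The theorems make no assertion about analytic sampling functions, or about the Anderson model itself, for which the problem in \cite{S84} was posed.
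\end{remark}

\end{document}
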